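\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Long wave instability of laminar shear flows in a channel for high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the linear stability of a laminar flow $U$ in the channel $\R\times[-1,1]$, with no-slip walls, for large Reynolds number $R$ and perturbations of arbitrary wavelength. We prove that every non-constant analytic profile with $U(-1)=U(1)$ is unstable for all sufficiently large $R$. No symmetry, convexity, sign or non-degeneracy condition is imposed, and the result extends to $C^2$ profiles that attain the wall velocity to finite order. We then turn to monotone flows without inflection points, which are known to be stable against waves much shorter than $R$. We show that this restriction on the wavelength cannot be removed: there are monotone, strictly concave flows, arbitrarily close to Couette flow in $C^2$, that are unstable for all sufficiently large $R$.
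\end{abstract}

\section{Introduction}

Let $U\in C^2([-1,1])$ be real valued. The laminar flow $\mathbf v=U(x_2)\hat i_1$, where $\hat i_1=(1,0)$, is a steady solution of
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t\mathbf v-R^{-1}\Delta\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla p=-R^{-1}U''\hat i_1,\quad \operatorname{div}\mathbf v=0&\text{in }\R\times(-1,1),\\
\mathbf v=U(\pm1)\hat i_1&\text{for }x_2=\pm1,
\end{cases}
\end{equation}
where $R$ is the Reynolds number. We linearize about this flow and look for a stream function $\phi(x_2)e^{i\alpha(x_1-ct)}$. With $x=x_2$ and $\beta=\alpha R$ we arrive at the Orr--Sommerfeld problem
\begin{equation}\label{eq:OS}
\LL(\phi''-\alpha^2\phi)=i\beta U''\phi,\qquad \phi(\pm1)=\phi'(\pm1)=0,
\end{equation}
in which
\begin{equation}\label{eq:L}
\LL=-\frac{d^2}{dx^2}+\alpha^2+i\beta(U-c).
\end{equation}
We regard $\alpha\ge0$ and $\beta>0$ as independent parameters, and denote by $\Sigma(\alpha,\beta)$ the set of $c\in\C$ for which \eqref{eq:OS} has a nonzero solution. Let $\C_+=\{\Im c>0\}$. The flow is called \emph{unstable at} $R$ if $\Sigma(\alpha,\alpha R)$ meets $\C_+$ for some $\alpha>0$.

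Our subject is the question of which profiles are stable when $R$ is large. Since the work of Heisenberg \cite{He}, Tollmien \cite{To} and Lin \cite{Lin} it has been expected that viscosity destabilizes channel flows in great generality (see the introduction of \cite{GGN1}). Couette flow is an exception \cite{Ro}, and recent results \cite{AH1,CWZ,AH3} suggest that monotone flows which are stable for the Euler equations are exceptions too. We confirm the first expectation when the two walls have the same velocity, and we disprove the second.

We say that $U$ \emph{attains $\nu$ to finite order} if, whenever $U(x_*)=\nu$, there are an integer $m\ge1$ and $a\neq0$ such that
\begin{equation}\label{eq:order}
U'(x)=ma\,(x-x_*)^{m-1}(1+o(1))\quad\text{as }x\to x_*.
\end{equation}
This holds for every $\nu$ if $U$ is analytic on $[-1,1]$ and non-constant. For $U\in C^\infty$ it excludes only zeros of $U-\nu$ of infinite order. Our first main result is the following.

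\begin{theorem}\label{thm:main}
Let $U\in C^2([-1,1])$ attain $\nu$ to finite order. Suppose that $U=\nu$ at two distinct points, each of which is an endpoint of $[-1,1]$ or a zero of $U'$. Then there exists $R_0$ such that $U$ is unstable at every $R\ge R_0$.

In particular, every non-constant analytic profile with $U(-1)=U(1)$ is unstable for all sufficiently large $R$.
\end{theorem}

Thus the fluid at rest is the only analytic laminar flow between fixed walls that remains stable as $R\to\infty$. In three dimensions the theorem also applies to moving walls.

\begin{corollary}\label{cor:3d}
Let $\mathbf U=(U_1(x_2),0,U_3(x_2))$ be an analytic laminar flow in $\R\times(-1,1)\times\R$. Unless
\[
\mathbf U(x_2)=\mathbf U(-1)+u(x_2)\,[\mathbf U(1)-\mathbf U(-1)]
\]
for some scalar function $u$, the linearized Navier--Stokes equations have a growing normal mode for all sufficiently large $R$.
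\end{corollary}

We next consider monotone flows. Almog and Helffer \cite[Theorem 1.1]{AH3} assume that
\begin{equation}\label{eq:AH}
U\in C^4([-1,1]),\qquad U'\ne0,\qquad \inf_{\nu\in\mathfrak D}\min\sigma\Big(-\frac{d^2}{dx^2}+\frac{U''}{U-\nu}\Big)>0,
\end{equation}
where $\mathfrak D=\{U(x):U''(x)=0\}$ and the operator carries Dirichlet conditions. Their theorem (in which $\lambda=ic-\alpha^2/\beta$) provides $\beta_0$ such that
\begin{equation}\label{eq:AH2}
\Sigma(\alpha,\beta)\subset\{\Im c<0\}\quad\text{for all }\alpha\geq0,\ \beta>\beta_0.
\end{equation}
Only wavenumbers $\alpha\le\beta_0/R$ are left out. The last condition in \eqref{eq:AH} is void on the class
\[
\mathcal C=\{U\in C^4([-1,1]):\ U'>0\text{ and }U''<0\text{ on }[-1,1]\}.
\]
Our second main result shows that the omitted waves can grow.

\begin{theorem}\label{thm:mono}
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is a polynomial $U\in\mathcal C$, with $U(\pm1)=\pm1$ and $-\varepsilon<U''<0$, which is unstable for all sufficiently large $R$.
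\item[(b)] Let $1\le p<\infty$. The profiles that are unstable for all sufficiently large $R$ contain an open and dense subset of $\mathcal C$ for the $W^{2,p}$ topology.
\end{enumerate}
\end{theorem}

Hence neither Rayleigh's criterion nor \eqref{eq:AH} implies stability in the infinite channel, even in a $C^2$ neighborhood of Couette flow. What must be added to \eqref{eq:AH} is a condition on the problem with $\alpha=0$, which does not involve $R$.

\begin{corollary}\label{cor:crit}
Let $U$ satisfy \eqref{eq:AH}. If $\Sigma(0,\beta)\subset\{\Im c<0\}$ for every $\beta>0$, then $\Sigma(\alpha,\alpha R)\subset\{\Im c<0\}$ for all sufficiently large $R$ and all $\alpha>0$. If $\Sigma(0,\beta)$ meets $\C_+$ for some $\beta>0$, then $U$ is unstable for all sufficiently large $R$.
\end{corollary}

Corollary \ref{cor:crit} is the only statement whose proof uses \cite{AH3}. We do not treat the borderline between its two alternatives, nor zeros of infinite order in Theorem \ref{thm:main}.

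The result closest to Theorem \ref{thm:main} is due to Grenier, Guo and Nguyen \cite{GGN1}, who prove instability for analytic, even profiles with $U'(-1)>0$. Symmetric flows are studied further in \cite{AH2}, and the neutral curve of Poiseuille flow is constructed in \cite{LWZ}. For boundary layers see \cite{GGN2,BDG}. Other results on Orr--Sommerfeld eigenvalues for large $\beta$ can be found in \cite{AH4,JW}.

The proof of Theorem \ref{thm:main} produces three kinds of modes. Generically they are Tollmien--Schlichting waves, with $\alpha\approx R^{-1/7}$ and growth rate of order $R^{-3/7}$, as in \cite{GGN1}. If $U'$ vanishes at two points where $U=\nu$, then $\alpha$ is fixed and the growth rate is bounded below. If $\nu=U(\pm1)$ is a regular value and $U'(-1)=U'(1)$, the leading term of the Tollmien--Schlichting relation cancels, and we find a mode with $\alpha\approx R^{-1}$.

The modes in Theorem \ref{thm:mono} also have $\alpha\approx R^{-1}$. This scaling was used by Cowley and Smith \cite{CS} in their formal study of non-monotone Couette--Poiseuille flows. Instability of a monotone flow with suction through the walls was observed numerically in \cite{DSW}. Unstable flows near Couette flow were constructed by Li and Lin \cite{LL}; theirs have inflection points and are already unstable for the Euler equations. We use instead a neutral wave which is amplified by a viscous wall layer, a mechanism described physically in \cite{BMM}.

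Several of our tools are classical: the unknown $\phi/(U-c)$ of long wave theory \cite{He,DH}, Kato's inequality, the Airy description of the wall layer \cite{DR}, and the unknown $(\phi'/U')'$ from the theory of the Prandtl equation \cite{AWXY,MW}. We combine them so as to reduce \eqref{eq:OS} to a finite linear system, without constructing a fundamental system of solutions across the critical layers.

The paper is organized as follows. In Section \ref{sec:2} we estimate the integrals that govern long inviscid waves and introduce the finite system. Section \ref{sec:3} contains pointwise bounds for $\LL$ and the analysis of the wall layers. In Section \ref{sec:4} we find unstable eigenvalues of \eqref{eq:OS} in several ranges of the parameters. The results stated above are deduced in the last section.

\section{Rayleigh estimates}\label{sec:2}

Instability is preserved by the reflection $x\mapsto-x$, by $(U,c,\phi)\mapsto(-U,-\bar c,\bar\phi)$, and by adding a constant to $U$. Until the end of Subsection \ref{sec:equal}, with the exception of Subsection \ref{sec:prel}, we assume that $U$ attains $\nu=0$ to finite order. Powers of complex numbers are principal unless stated otherwise.

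The zeros of $U$, together with the endpoints, form a finite set
\[
-1=x_0<x_1<\dots<x_N=1.
\]
Let $m_j$ be the order of $x_j$ in \eqref{eq:order}, with $m_j=0$ if $U(x_j)\ne0$. Set $y_0=-1$, $y_{N+1}=1$, and $y_j=(x_{j-1}+x_j)/2$ for $1\le j\le N$. Let further
\[
J_j=[y_j,y_{j+1}],\qquad M_j=\int_{x_{j-1}}^{x_j}U^2\,dx>0,\qquad a_\pm=\mp U'(\pm1).
\]
We write $c=\delta z$, where $\delta>0$ is small and $z$ lies in a compact set $K\subset\C_+$, and put
\[
w=U-c,\qquad \rho=|U|+\delta,\qquad e_j=\int_{J_j}w^{-2}\,dx.
\]
Constants may depend on $U$ and $K$. We have $|w|\approx\rho$, and $|U|\approx|x-x_j|^{m_j}$ on $J_j$. In particular,
\begin{equation}\label{eq:rho}
\rho(x')\le C\rho(x)\quad\text{if }x\in J_j\text{ and }x'\text{ lies between }x_j\text{ and }x.
\end{equation}
Since also $|U'|\le C|x-x_j|^{m_j-1}$ on $J_j$ when $m_j\ge1$, rescaling gives
\begin{equation}\label{eq:int}
\int_{-1}^1\frac{|U'|}{\rho^2}\,dx\le\frac C\delta,\qquad
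\int_{J_j}\frac{dx}{\rho^{2}}\le\begin{cases}C\delta^{1/m_j-2}&m_j\ge1,\\ C&m_j=0.\end{cases}
\end{equation}

\begin{lemma}\label{lem:ej}
The following hold as $\delta\to0$, uniformly for $z\in K$.
\begin{enumerate}
\item[(a)] If $m_j\ge2$, then $\delta^{2-1/m_j}e_j\to\gamma_jz^{1/m_j-2}$, where $\gamma_j\ne0$ and $-\pi/m_j\le\arg\gamma_j\le0$.
\item[(b)] If $m_j=1$, then $e_j=\OO(|\log\delta|)$ for $|x_j|<1$, and $e_j=-(a_\pm c)^{-1}+\OO(|\log\delta|)$ for $x_j=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $m=m_j$ and substitute $x=x_j\pm\delta^{1/m}s$. By dominated convergence, each side of $x_j$ contributes an integral $\int_0^\infty(as^m-z)^{-2}ds$ with $a\in\R\setminus\{0\}$. It is a positive multiple of $z^{1/m-2}$ if $a<0$, and of
\[
(-z)^{1/m-2}=e^{-i\pi/m}z^{1/m-2}
\]
if $a>0$. Adding the one or two contributions proves (a).

(b) On any interval $[p,q]$ where $U'\ne0$ we have
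\begin{equation}\label{eq:ibp}
\int_p^q\frac{dx}{w^2}=-\frac1{U'w}\Big|_p^q-\int_p^q\frac{U''}{(U')^2w}\,dx.
\end{equation}
We apply this in a fixed neighborhood of $x_j$, where $\int\rho^{-1}dx=\OO(|\log\delta|)$.
\end{proof}

With $\phi=wf$ the Rayleigh equation reads $(w^2f')'=\alpha^2w^2f$. For small $\alpha$ and $c$ we expect $f$ to be nearly constant between the points $x_j$, and to jump at $x_j$ in proportion to $Q=\alpha^{-2}w^2f'$. This leads to the following system. Given $\kappa_0,\dots,\kappa_N\in\C\cup\{\infty\}$ and $g\in\C^N$, we seek $F_1,\dots,F_N$ and $Q_0,\dots,Q_N$ such that, with $F_0=F_{N+1}=0$,
\begin{subequations}\label{eq:chain}
\begin{align}
Q_j-Q_{j-1}&=M_j(F_j+g_j),&&1\le j\le N,\label{eq:chain1}\\
F_{j+1}-F_j&=\kappa_jQ_j,&&0\le j\le N.\label{eq:chain2}
\end{align}
\end{subequations}
If $\kappa_j=\infty$, then \eqref{eq:chain2} means $Q_j=0$.

When the $\kappa_j$ depend on $z$, we call $z_0\in\C_+$ an \emph{isolated resonance} if \eqref{eq:chain} with $g=0$ has a solution with $F\ne0$ at $z_0$, and only the zero solution at all other points near $z_0$.

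\begin{lemma}\label{lem:green}
Let $(F^0,Q^0)$ solve \eqref{eq:chain} with $g=0$, and let $F^0\ne0$. Then \eqref{eq:chain} has no solution for $g=\overline{F^0}$.
\end{lemma}

\begin{proof}
If $(F,Q)$ were a solution, summation by parts would give
\[
\sum_{j=1}^NM_j(F_j+g_j)F_j^0=-\sum_{\kappa_j\ne\infty}\kappa_jQ_jQ_j^0=\sum_{j=1}^NM_jF_j^0F_j.
\]
Hence $\sum M_j|F_j^0|^2=0$, which is false.
\end{proof}

\begin{lemma}\label{lem:inviscid}
Let $m\ge2$. Suppose that each $\kappa_j$ is $0$, $\infty$, or $\gamma_jz^{1/m-2}$ with $\gamma_j\neq0$ and $-\pi/m\le\arg\gamma_j\le0$. Suppose further that at least two of the $\kappa_j$ are nonzero and that at most one is infinite. Then there exists an isolated resonance.
\end{lemma}

\begin{proof}
Let $j_0<\dots<j_n$, $n\ge1$, be the indices for which $\kappa_j\ne0$. By \eqref{eq:chain2}, $F_j$ has a constant value $G_l$ for $j_{l-1}<j\le j_l$, and vanishes for $j\le j_0$ and $j>j_n$. Setting $G_0=G_{n+1}=0$, and $\gamma_j^{-1}=0$ if $\kappa_j=\infty$, we also have
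\[
Q_{j_l}=z^{2-1/m}\gamma_{j_l}^{-1}(G_{l+1}-G_l).
\]
The other $Q_j$ are determined by \eqref{eq:chain1}. The homogeneous system is thus equivalent to $(z^{2-1/m}\mathsf K+\mathsf M)G=0$ in $\C^n$, where $\mathsf M$ is diagonal and positive, and
\[
\langle\mathsf KG,G\rangle=\sum_{l=0}^n\gamma_{j_l}^{-1}|G_{l+1}-G_l|^2.
\]
At most one coefficient in this sum vanishes. Hence, for $G\ne0$, the sum is nonzero and its argument lies in $[0,\pi/m]$. The same is then true of every eigenvalue $\lambda$ of $\mathsf M^{-1}\mathsf K$. The equation $z^{2-1/m}=-1/\lambda$ has a solution with
\[
\arg z=\frac{\pi-\arg\lambda}{2-1/m}\in(0,\pi),
\]
and only finitely many $z\in\C_+$ solve one of these equations.
\end{proof}

\section{One-dimensional Schr\"odinger estimates}\label{sec:3}

We begin with a pointwise bound for the Neumann problem.

\begin{lemma}\label{lem:kato}
Let $c\in\C_+$, $h\in C([-1,1])$ and $b_\pm\in\C$. The problem $\LL v=h$, $v'(\pm1)=b_\pm$ has a unique solution, which is holomorphic in $c$. If $\mu:=(\beta\Im c)^{1/2}\ge1$, then, with an absolute constant $C$,
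\[
|v(x)|\le\frac C\mu\Big(\int_{-1}^1e^{-\mu|x-y|}|h(y)|\,dy+\sum_\pm|b_\pm|e^{-\mu(1\mp x)}\Big).
\]
\end{lemma}

\begin{proof}
The real part of the potential in \eqref{eq:L} is at least $\mu^2$, so the first claim follows from the Lax--Milgram lemma. For $\eta>0$ let $u=(|v|^2+\eta^2)^{1/2}$. Then $|u'|\le|v'|$, and
\[
uu''\ge\Re(\bar vv'')\ge\mu^2|v|^2-|h||v|.
\]
Hence $-u''+\mu^2(u-\eta)\le|h|$ and $|u'(\pm1)|\le|b_\pm|$. The Neumann Green function of $-d^2/dx^2+\mu^2$ is positive and, for $x\le y$, equals
\[
\frac{\cosh\mu(1+x)\,\cosh\mu(1-y)}{\mu\sinh2\mu}\le\frac C\mu e^{-\mu|x-y|}.
\]
We use it to bound $u-\eta$, and let $\eta\to0$.
\end{proof}

Define $\theta_\pm$, and $\Theta f$ for $f\in C([-1,1])$, by
\begin{equation}\label{eq:theta}
\begin{cases}
\LL\theta_\pm=0,\\ \theta_\pm'(\pm1)=-1,\quad\theta'_\pm(\mp1)=0,
\end{cases}
\qquad
\begin{cases}
\LL(\Theta f)=wU''f,\\ (\Theta f)'(\pm1)=0.
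\end{cases}
\end{equation}

\begin{lemma}\label{lem:visc}
Let $c=\delta z$ with $z\in K$ and $\delta$ small. Suppose that $\beta\delta^3\ge1$, so that $\ell:=(\beta\delta)^{-1/2}\le\delta$. Then
\begin{equation}\label{eq:point}
|\theta_\pm|\le C\ell\,e^{-(1\mp x)/(C\ell)},\qquad|\Theta f|\le C\ell^2\rho\,\|f\|_\infty,
\end{equation}
and for every interval $J\subset[-1,1]$
\begin{equation}\label{eq:weak}
\Big|\int_J\frac{\theta_\pm'}{w^2}\,dx\Big|\le\frac{C\ell}{\delta^2}\,e^{-\operatorname{dist}(J,\pm1)/(C\ell)},\qquad
\Big|\int_J\frac{(\Theta f)'}{w^2}\,dx\Big|\le\frac{C\ell^2}\delta\|f\|_\infty.
\end{equation}
If $U(\pm1)\ne0$, the first integral in \eqref{eq:weak} is $\OO(\ell)$.
\end{lemma}

\begin{proof}
Here $\mu\approx1/\ell$. Since $|w(y)|\le C(\rho(x)+|x-y|)$ and $\ell\le\rho$, Lemma \ref{lem:kato} gives \eqref{eq:point}. To obtain \eqref{eq:weak} we use \eqref{eq:point}, \eqref{eq:int}, and
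\begin{equation}\label{eq:ibp2}
\int_J\frac{v'}{w^2}\,dx=\frac v{w^2}\Big|_{\partial J}+2\int_J\frac{U'v}{w^3}\,dx.
\end{equation}
If $U(\pm1)\ne0$, then $|w|\ge1/C$ in a fixed neighborhood of $\pm1$. We apply \eqref{eq:ibp2} in that neighborhood and \eqref{eq:weak} outside it.
\end{proof}

We turn to the layer at a wall where the shear does not vanish. For $a\in\R\setminus\{0\}$ and $z\in\C_+$, the unique bounded solution on $[0,\infty)$ of
\begin{equation}\label{eq:Omega}
\Omega''=i(as-z)\Omega,\qquad\Omega'(0)=-1
\end{equation}
is
\[
\Omega_{a,z}(s)=-\frac{\Ai(\zeta+ks)}{k\Ai'(\zeta)},\qquad k=|a|^{1/3}e^{i\pi\operatorname{sgn}(a)/6},\qquad\zeta=-\frac{iz}{k^2}.
\]
Note that $k^3=ia$ and $|\arg(\zeta+ks)|<5\pi/6$, whereas the zeros of $\Ai'$ are negative. We define a holomorphic function on $\C_+$ by
\begin{equation}\label{eq:A}
A_a(z)=\int_0^\infty\frac{1+\Omega_{a,z}'(s)}{(as-z)^2}\,ds=\frac ia\int_0^\infty\Omega_{a,z}(s)\,ds.
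\end{equation}
The second equality is an integration by parts.

We recall the classical expansions \cite[Appendix]{DR}, valid as $\zeta\to\infty$ in $|\arg\zeta|\le5\pi/6$. With $X=(2\sqrt\pi)^{-1}\exp(-\frac23\zeta^{3/2})$,
\begin{equation}\label{eq:airy}
\begin{split}
\Ai(\zeta)&=\zeta^{-1/4}X\big(1+\OO(\zeta^{-3/2})\big),\\
\Ai'(\zeta)&=-\zeta^{1/4}X\big(1+\tfrac7{48}\zeta^{-3/2}+\OO(\zeta^{-3})\big),\\
\int_\zeta^{+\infty}\Ai(t)\,dt&=\zeta^{-3/4}X\big(1-\tfrac{41}{48}\zeta^{-3/2}+\OO(\zeta^{-3})\big).
\end{split}
\end{equation}
They give $A_a=-(az)^{-1}(1-\zeta^{-3/2}+\OO(\zeta^{-3}))$. As $\zeta^{3/2}=(-iz)^{3/2}/(ia)$, we obtain
\begin{equation}\label{eq:Aasym}
A_a(z)=-\frac1{az}-\frac1{z^2\sqrt{-iz}}+\OO(|z|^{-4})\quad\text{as }z\to\infty\text{ in }\C_+.
\end{equation}

\begin{lemma}\label{lem:wall}
Suppose that $x_j=\pm1$ and $m_j=1$. Let $\beta=\delta^{-3}$ and $0\le\alpha\le1$. Then, uniformly for $z\in K$,
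\[
\delta\int_{J_j}\frac{1+\theta_\pm'}{w^2}\,dx\to A_{a_\pm}(z)\quad\text{as }\delta\to0.
\]
\end{lemma}

\begin{proof}
Set
\[
\Omega_\delta(s)=\mp\delta^{-1}\theta_\pm(\pm(1-\delta s)),\qquad w_\delta(s)=\delta^{-1}w(\pm(1-\delta s)).
\]
The quantity in question is the integral of $(1+\Omega_\delta')w_\delta^{-2}$ over the rescaled interval, on which $|w_\delta|\approx1+s$. We have $\Omega_\delta''=(\alpha^2\delta^2+iw_\delta)\Omega_\delta$ and $\Omega_\delta'(0)=-1$, and \eqref{eq:point} gives $|\Omega_\delta|\le Ce^{-s/C}$. Hence $\Omega'_\delta$ and $\Omega''_\delta$ are uniformly bounded.

Let $\delta_n\to0$ and $z_n\to z$. Any $C^1_{\rm loc}$ limit of $\Omega_{\delta_n}$ is a bounded solution of \eqref{eq:Omega} with $a=a_\pm$, and so equals $\Omega_{a_\pm,z}$. Dominated convergence completes the proof.
\end{proof}

\begin{lemma}\label{lem:TS}
Let $a_1,\dots,a_n$ be nonzero real numbers with positive sum, and let $M>0$. For sufficiently large $\sigma$ there exists $z_0\in\C_+$ at which no $A_{a_l}$ vanishes, and which is an isolated zero of $\sigma M+\sum_l1/A_{a_l}$.
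\end{lemma}

\begin{proof}
By \eqref{eq:Aasym} we have, for large $z$,
\[
\frac1{A_a(z)}=-az+\frac{a^2}{\sqrt{-iz}}+\OO(|z|^{-2}).
\]
Let $\mathsf a=\sum a_l$, $\mathsf b=\sum a_l^2$, $T=\sigma M/\mathsf a$, and $z_1=T+(\mathsf b/\mathsf a)e^{i\pi/4}T^{-1/2}$. For large $T$ the disc $|z-z_1|\le1/T$ lies in $\C_+$. On it our function equals $-\mathsf a(z-z_1)+\OO(T^{-2})$, so Rouch\'e's theorem applies.
\end{proof}

\section{Orr--Sommerfeld estimates}\label{sec:4}

\subsection{Preliminaries}\label{sec:prel}

In this subsection $U\in C^2([-1,1])$ is arbitrary.

\begin{lemma}\label{lem:system}
Let $c\in\C_+$. Suppose that $(f,P)\neq0$ is a $C^1$ solution of
\begin{equation}\label{eq:system}
w^2f'=P+v',\qquad P'=\alpha^2(w^2f-v),\qquad f(\pm1)=0,
\end{equation}
where $v=\Theta f+P(-1)\theta_-+P(1)\theta_+$. Then $c\in\Sigma(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Set $\phi=wf$. By \eqref{eq:theta}, $\LL v=U''\phi$ and $v'(\pm1)=-P(\pm1)$. Thus $f'(\pm1)=0$, and $\phi$ satisfies the boundary conditions. Moreover,
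\[
w\phi''-U''\phi=(w^2f')'=P'+v''=\alpha^2w\phi+i\beta wv-U''\phi.
\]
Hence $\phi''-\alpha^2\phi=i\beta v$, and \eqref{eq:OS} follows. If $\phi=0$, then $f$, $v$ and $P$ all vanish.
\end{proof}

\begin{lemma}\label{lem:cont}
\begin{enumerate}
\item[(a)] There exists $C=C(U)$ such that every $c\in\Sigma(\alpha,\beta)$ satisfies $|\Re c|\le C$ and $\Im c\le C-\pi^2/(4\beta)$.
\item[(b)] $\Sigma(\alpha,\beta)$ is the zero set of an entire function of $c$, which is jointly continuous in $(c,\alpha,\beta,U)$ for the $C^1$ topology on $U$.
\item[(c)] If $\Sigma(0,\beta_*)$ meets $\C_+$ for some $\beta_*>0$, then there exists $R_0$ such that every profile in a $C^1$ neighborhood of $U$ is unstable at every $R\ge R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega=\phi''-\alpha^2\phi$ and $\mathcal E=\|\phi'\|_2^2+\alpha^2\|\phi\|_2^2$. Testing \eqref{eq:OS} with $\bar\phi$ gives
\[
\|\omega\|_2^2-i\beta c\,\mathcal E+i\beta\int_{-1}^1\big(U(|\phi'|^2+\alpha^2|\phi|^2)+U'\phi'\bar\phi+U''|\phi|^2\big)dx=0.
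\]
By Poincar\'e's inequality the integral is $\OO(\mathcal E)$, and $\|\omega\|_2^2\ge\pi^2\mathcal E/4$. This proves (a).

The differential equation in \eqref{eq:OS} is equivalent to
\[
\phi''=\alpha^2\phi+\omega,\qquad\omega'=i\beta(w\phi'-U'\phi-P),\qquad P'=\alpha^2\Big(w\phi-\frac\omega{i\beta}\Big),
\]
whose coefficients involve only $U$ and $U'$. Take the two solutions for which $(\phi,\phi',\omega,P)$ equals $(0,0,1,0)$ and $(0,0,0,1)$ at $x=-1$. The function $(\phi_1\phi_2'-\phi_2\phi_1')(1)$ has the properties stated in (b).

By (a) this function does not vanish identically in $c$. Hence (c) follows from Hurwitz's theorem, with $\beta=\beta_*$ and $\alpha=\beta_*/R$.
\end{proof}

\subsection{Small $\alpha$ and $|c|$}

We consider two regimes, and attach coefficients $\kappa_j(z)$ to each.

\smallskip\noindent
\emph{Regime I.} For a fixed integer $m\ge2$,
\[
\alpha^2=\delta^{2-1/m},\qquad\beta\ge\delta^{-5},\qquad
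\kappa_j=\begin{cases}0&m_j<m,\\ \gamma_jz^{1/m-2}&m_j=m,\\ \infty&m_j>m.\end{cases}
\]
\emph{Regime II.} For a fixed $\sigma>0$,
\[
\alpha^2=\sigma\delta,\qquad\beta=\delta^{-3},\qquad
\kappa_j=\begin{cases}\sigma A_{a_\pm}(z)&m_j=1\text{ and }x_j=\pm1,\\ \infty&m_j\ge2,\\ 0&\text{otherwise}.\end{cases}
\]

\begin{proposition}\label{prop:chain}
In either regime, let $z_0$ be an isolated resonance of \eqref{eq:chain}, and let $B\subset\C_+$ be a sufficiently small closed disc centered at $z_0$. Then there exists $\delta_0>0$ such that $\Sigma(\alpha,\beta)$ meets $\delta B$ for all $\delta<\delta_0$ and all $\beta$ allowed in the regime.
\end{proposition}

\begin{proof}
We identify $g\in\C^N$ with the step function equal to $g_j$ on $(x_{j-1},x_j)$. For $c=\delta z$ and $z\in B$, consider
\begin{equation}\label{eq:forced}
\begin{gathered}
w^2f'=\alpha^2Q+v',\qquad Q'=w^2f-v+U^2g,\qquad f(\pm1)=0,\\
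v=\Theta f+\alpha^2Q(-1)\theta_-+\alpha^2Q(1)\theta_+.
\end{gathered}
\end{equation}
For $g=0$ this is \eqref{eq:system} with $P=\alpha^2Q$. Write $\|(f,Q)\|=\|f\|_\infty+\|Q\|_\infty$.

\medskip
\emph{Step 1:} \emph{Consider solutions of \eqref{eq:forced} along a sequence for which $\delta\to0$, the parameters $z$ and $g$ converge, and $\|(f,Q)\|$ is bounded. We prove that, along a subsequence, the limits $F_j=\lim f(y_j)$ and $Q_j=\lim Q(x_j)$ exist and solve \eqref{eq:chain} for the limiting $z$ and $g$. If all the $F_j$, $Q_j$ and the limit of $g$ vanish, then $\|(f,Q)\|\to0$.}

\smallskip
Pass to a subsequence along which the limits exist. In both regimes $\ell\le\delta$ and $\alpha^2\le C\delta$. Hence \eqref{eq:point} gives $|v|\le C\delta^2$, and so $|Q'|\le C\rho^2$. By \eqref{eq:rho},
\[
|Q(x)-Q(x_j)|\le C\rho(x)^2\quad\text{on }J_j.
\]
Let $\theta_0=\theta_-$, $\theta_N=\theta_+$, and $\theta_j=0$ for $0<j<N$. We divide the first equation in \eqref{eq:forced} by $w^2$, integrate, and use \eqref{eq:weak}. Uniformly for $x\in J_j$, this yields
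\begin{equation}\label{eq:jump}
f(x)-f(y_j)=Q(x_j)\,k_j(x)+o(1),\qquad k_j(x):=\alpha^2\int_{y_j}^x\frac{1+\theta_j'}{w^2}\,dx'.
\end{equation}
We claim that
\begin{equation}\label{eq:kj}
k_j(y_{j+1})\to\kappa_j\ \text{ in }\C\cup\{\infty\},\qquad\sup_{J_j}|k_j|\le C\big(1+|k_j(y_{j+1})|\big).
\end{equation}

In Regime I we have $\ell\le\delta^2$, so by \eqref{eq:weak} the contribution of $\theta_j$ to $k_j$ is $\OO(\alpha^2)$. If $m_j<m$, then $k_j\to0$ uniformly by \eqref{eq:int}. If $m_j\ge m$, then \eqref{eq:int} and Lemma \ref{lem:ej}(a) give \eqref{eq:kj}.

In Regime II the contribution of $\theta_j$ is bounded, and it tends to zero if $m_j=0$. In that case $k_j\to0$ uniformly. If $m_j=1$, then $k_j$ is bounded by \eqref{eq:int}. Its limit at $y_{j+1}$ is given by Lemma \ref{lem:ej}(b) at an interior point, and by Lemma \ref{lem:wall} at a wall. If $m_j\ge2$, then $\alpha^2|e_j|\approx\delta^{1/m_j-1}\to\infty$, and $\alpha^2\int_{J_j}\rho^{-2}dx$ is at most of the same order. This proves \eqref{eq:kj}.

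Taking $x=y_{j+1}$ in \eqref{eq:jump} now gives \eqref{eq:chain2}, including the case $\kappa_j=\infty$. On a compact subinterval of $(x_{j-1},x_j)$ the function $|w|$ is bounded below, so \eqref{eq:forced} and \eqref{eq:weak} show that $f\to F_j$ there. We integrate the equation for $Q$ over $(x_{j-1},x_j)$ and obtain \eqref{eq:chain1} by dominated convergence.

Finally, \eqref{eq:jump} and \eqref{eq:kj} imply
\[
\sup_{J_j}|f-f(y_j)|\le C\big(|Q(x_j)|+|f(y_{j+1})-f(y_j)|\big)+o(1).
\]
If all the limits vanish, then $\|f\|_\infty\to0$, and the equation for $Q$ gives $\|Q\|_\infty\to0$.

\medskip
\emph{Step 2:} \emph{We prove the proposition.}

\smallskip
Take $B$ so small that the homogeneous system \eqref{eq:chain} has only the zero solution on $\partial B$. Let $(F^0,Q^0)$ be a homogeneous solution at $z_0$ with $F^0\ne0$, and set $g=\overline{F^0}$. Suppose for a contradiction that $\Sigma(\alpha_n,\beta_n)\cap\delta_nB=\emptyset$ along a sequence with $\delta_n\to0$.

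Problem \eqref{eq:forced} is equivalent to
\begin{align*}
f(x)&=\int_{-1}^x(\alpha^2Q+v')w^{-2}dx',\\
Q(x)&=Q(-1)-f(1)+\int_{-1}^x(w^2f-v+U^2g)\,dx'.
\end{align*}
The part of the right-hand side that is linear in $(f,Q)$ is a compact operator on $C([-1,1])^2$, holomorphic in $z$. By Lemma \ref{lem:system} and the Fredholm alternative there is a unique solution $X_n(z)$, holomorphic near $B$. By the maximum principle, $\max_B\|X_n\|$ is attained at some $z_n\in\partial B$.

If $\|X_n(z_n)\|$ were unbounded, we could apply Step 1 to a subsequence of $X_n(z_n)/\|X_n(z_n)\|$. The limit would solve the homogeneous system at a point of $\partial B$, and hence vanish. By the last assertion of Step 1, this is impossible for a sequence of norm one.

Therefore $X_n(z_0)$ is bounded. Step 1 now provides a solution of \eqref{eq:chain} at $z_0$ with $g=\overline{F^0}$, contrary to Lemma \ref{lem:green}.
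\end{proof}

\subsection{The case $\alpha=0$ with equal wall shears}\label{sec:equal}

Lemma \ref{lem:TS} gives no information when $a_-+a_+=0$. In that case we work with $\alpha=0$ and use the function
\[
E(c)=\int_{-1}^1\frac{dx}{(U-c)^2}.
\]

\begin{proposition}\label{prop:equal}
Suppose that all zeros of $U$ are simple, that $U(\pm1)=0$, and that $U'(-1)=U'(1)$. Then $\Sigma(0,\beta)$ meets $\C_+$ for some $\beta>0$.
\end{proposition}

\begin{proof}
Let $\vartheta=12\pi/25$, $\eta=\pi/25$, and
\[
S=\{\xi:0<|\xi|<r_0,\ |\arg\xi|<\vartheta\},
\]
with $r_0$ small. We write $c=i\xi$, $\delta=|\xi|$ and $t=\beta^{-1/2}$, and assume that $\xi\in S$ and $0<t\le\delta^2$. The preceding estimates apply, with $K$ an arc of the unit circle and $\ell=t\delta^{-1/2}\le\delta^{3/2}$.

Set $H(\xi)=\frac12\xi^{5/2}E(i\xi)$. Since $a_-+a_+=0$, Lemma \ref{lem:ej}(b) gives $E=\OO(|\log\delta|)$. Thus, for small $r_0$,
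\begin{equation}\label{eq:Hup}
|H(\xi)|\le|\xi|^{9/4}\quad\text{in }S.
\end{equation}
Moreover $H\not\equiv0$, because $c^2E(c)\to2$ at infinity.

\medskip
\emph{Step 1:} \emph{We construct a function $\Phi$, holomorphic in $\xi$ and continuous in $(\xi,t)$, whose zeros give points of $\Sigma(0,\beta)$, such that}
\begin{equation}\label{eq:Phi}
\Phi(\xi,t)=H(\xi)+t\big(1+\OO(\delta^{1/2})\big).
\end{equation}

Take $P\equiv1$ in \eqref{eq:system}. By \eqref{eq:weak} and \eqref{eq:int}, the equation
\[
f(x)=\int_{-1}^x\big(1+\theta_-'+\theta_+'+(\Theta f)'\big)w^{-2}dx'
\]
is solved by a Neumann series, and $\|f\|_\infty\le C/\delta$. By Lemma \ref{lem:system}, $f(1)=0$ implies $c\in\Sigma(0,\beta)$. Using \eqref{eq:weak}, \eqref{eq:ibp2} and \eqref{eq:point} we find
\[
f(1)=E(c)+\frac{\theta_+(1)-\theta_-(-1)}{c^2}+\OO(\ell^2\delta^{-3}).
\]
Let $k_0=(\beta\xi)^{1/2}$, so that $\Re k_0\ge\mu\approx1/\ell$. The function $\tilde\theta=\theta_--k_0^{-1}e^{-k_0(1+x)}$ satisfies
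\[
\LL\tilde\theta=-i\beta Uk_0^{-1}e^{-k_0(1+x)}=\OO(\beta\ell^2),\qquad\tilde\theta'(-1)=0,\qquad\tilde\theta'(1)=e^{-2k_0}.
\]
By Lemma \ref{lem:kato}, $\tilde\theta=\OO(\beta\ell^4)=\OO(\ell^2/\delta)$. Hence $\theta_-(-1)=k_0^{-1}+\OO(\ell^2/\delta)$, and likewise $\theta_+(1)=-k_0^{-1}+\OO(\ell^2/\delta)$. It follows that
\[
f(1)=E(c)+2t\xi^{-5/2}+\OO(t^2\delta^{-4}).
\]
As $t\le\delta^2$, the function $\Phi=\frac12\xi^{5/2}f(1)$ satisfies \eqref{eq:Phi}.

\medskip
\emph{Step 2:} \emph{We prove that if $\Phi$ has no zeros, then $H$ has none, and the oscillation of $\arg H$ on $S$ is at most $2\pi+2\eta$.}

\smallskip
Letting $t\to0$, we see by Hurwitz's theorem that $H\ne0$ in $S$. Thus $\Phi$ extends to $t=0$ as a continuous function without zeros. For small $r_0$, \eqref{eq:Phi} shows that $\Phi-H$ lies in the closed convex cone $\Gamma=\{|\arg\cdot|\le\eta\}\cup\{0\}$. Together with \eqref{eq:Hup}, it also gives $\Re\Phi(\xi,\delta^2)>0$.

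Start from the principal argument of $\Phi(\xi,\delta^2)$ and continue it as $t$ decreases to $0$. This defines a continuous branch $h(\xi)$ of $\arg H(\xi)$. If $-H(\xi)\notin\Gamma$, then $H(\xi)+\Gamma$ does not meet $(-\infty,0]$. In that case $h(\xi)$ is the principal argument, and $|h(\xi)|<\pi-\eta$. Consequently $h$ takes its values in
\[
(-\pi+\eta,\pi-\eta)\ \cup\ \bigcup_{n\in\mathbb Z}\big[(2n+1)\pi-\eta,\,(2n+1)\pi+\eta\big].
\]
The range of $h$ is an interval, and no interval in this set is longer than $2\pi+2\eta$.

\medskip
\emph{Step 3:} \emph{We prove that $\Phi$ has a zero.}

\smallskip
Otherwise, by Step 2, there is a real $\gamma$ for which a branch of
\[
G=(e^{i\gamma}H)^{\pi/(2\pi+2\eta)}
\]
has nonnegative real part in $S$. By \eqref{eq:Hup} it is not constant, so $\Re G>0$. In the variable $s=\xi^{\pi/(2\vartheta)}$ the sector $S$ becomes a half-disc. Harnack's inequality in a disc $|s-s_0|<s_0$ gives $\Re G\ge s/C$ for small $s>0$. Hence, for small $\xi>0$,
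\[
|H(\xi)|\ge C^{-1}\xi^{(\pi+\eta)/\vartheta}=C^{-1}\xi^{13/6}.
\]
Since $13/6<9/4$, this contradicts \eqref{eq:Hup}.
\end{proof}

\subsection{The case $\alpha=0$ for monotone flows}

In this subsection $U\in C^\infty([-1,1])$, $U'>0$, and $U''$ has compact support in $(-1,1)$. Let $U_\pm=U(\pm1)$ and, as before, $a_\pm=\mp U'(\pm1)$. By \eqref{eq:ibp},
\begin{equation}\label{eq:E}
E(c)=-\frac1{U'(-1)(c-U_-)}-\frac1{U'(1)(U_+-c)}-\int_{-1}^1\frac{U''}{(U')^2(U-c)}\,dx.
\end{equation}
This formula extends $E$ holomorphically across $(U_-,U_+)\setminus U(\supp U'')$, where it is real.

\begin{proposition}\label{prop:mono}
Let $c_0\notin U(\supp U'')$ satisfy
\[
U_-<c_0<\tfrac12(U_-+U_+),\qquad E(c_0)=0,\qquad E'(c_0)>0.
\]
Set
\[
\tau=\frac{e^{i\pi/4}(c_0-U_-)^{-5/2}+e^{-i\pi/4}(U_+-c_0)^{-5/2}}{E'(c_0)},
\]
so that $\Im\tau>0$. Then, for all sufficiently large $\beta$, the set $\Sigma(0,\beta)$ meets the disc
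\[
B_\beta=\{c:|c-c_0-\tau\beta^{-1/2}|\le\beta^{-3/4}\}\subset\C_+.
\]
\end{proposition}

\begin{proof}
Throughout the proof $c\in B_\beta$, so that $\beta\Im c\approx\beta^{1/2}$. On $\supp U''$ we have $|w|\ge1/C$.

\medskip
\emph{Step 1:} \emph{Reduction to a scalar equation.}

\smallskip
Let $q_1=2U''/U'$ and $q_0=U'''/U'$. For a function $u$ set
\[
\mathcal Iu(x)=\int_{-1}^xu\,dx',\qquad\mathcal Nu=-u''-(q_1u+q_0\mathcal Iu)'.
\]
Consider the problem
\begin{equation}\label{eq:crocco}
\mathcal Nu+i\beta wu=-i\beta\frac{U''}{(U')^2},\qquad u'(\pm1)=-\frac{i\beta}{U'(\pm1)}.
\end{equation}
The real part of the associated form on $H^1(-1,1)$ is at least
\begin{equation}\label{eq:coer}
\|u'\|_2^2+\beta\Im c\,\|u\|_2^2-C\|u\|_2\|u'\|_2\ge\tfrac12\big(\|u'\|_2^2+\beta\Im c\,\|u\|_2^2\big)
\end{equation}
for large $\beta$. Hence \eqref{eq:crocco} has a unique solution, holomorphic in $c$.

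We claim that $\mathcal Iu(1)=0$ implies $c\in\Sigma(0,\beta)$. Let $h=\mathcal Iu$ and $\phi=\mathcal I(U'h)$, so that $\phi'(\pm1)=\phi(-1)=0$. Set
\[
Y=\frac{\phi'''-i\beta(w\phi'-U'\phi)+i\beta}{U'}=u'+q_1u+q_0h-i\beta(wh-\phi)+\frac{i\beta}{U'}.
\]
Since $(wh-\phi)'=wu$, problem \eqref{eq:crocco} gives $Y'=0$ and $Y(\pm1)=i\beta\phi(\pm1)$. Therefore $Y\equiv0$ and $\phi(1)=0$. Differentiating $U'Y=0$ gives \eqref{eq:OS} with $\alpha=0$. Clearly $\phi\ne0$.

\medskip
\emph{Step 2:} \emph{The wall layers.}

\smallskip
Choose $d>0$ so small that $U''=0$ and $U\ne c_0$ whenever $1-|x|\le3d$. Let $\chi$ be smooth, equal to $1$ on $[0,d]$ and to $0$ on $[2d,\infty)$. With $\delta=\beta^{-1/3}$ and $z_\pm=(c-U_\pm)/\delta$, define
\[
u_\pm(x)=\frac i{a_\pm\delta^2}\,\chi(1\mp x)\,\Omega_{a_\pm,z_\pm}\Big(\frac{1\mp x}\delta\Big).
\]
Then $u_\pm$ satisfies the boundary condition in \eqref{eq:crocco} at $\pm1$, and $\LL u_\pm=0$ for $1\mp x\le d$.

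For $d\le\delta s\le2d$, the exponent in \eqref{eq:airy} satisfies
\[
\Re\tfrac23\big[(\zeta+ks)^{3/2}-\zeta^{3/2}\big]=\int_0^s\Re\sqrt{i(a_\pm s'-z_\pm)}\,ds'\ge\beta^{1/2}/C.
\]
Indeed, the radicand has positive real part and modulus of order $1/\delta$. Hence $\Omega(s)$, $\Omega'(s)$ and $\int_s^\infty\Omega\,ds'$ are $\OO(e^{-\beta^{1/2}/C})$ for these $s$. It follows that $\LL u_\pm$ is exponentially small. By \eqref{eq:A} and \eqref{eq:Aasym},
\begin{equation}\label{eq:layerint}
\int_{-1}^1u_\pm\,dx=-\frac1{a_\pm(c-U_\pm)}-\frac{\beta^{-1/2}}{(c-U_\pm)^2\sqrt{-i(c-U_\pm)}}+\OO(\beta^{-1}).
\end{equation}

\emph{Step 3:} \emph{Expansion of $\mathcal Iu(1)$.}

\smallskip
Let $u_1=-U''/((U')^2w)$ and $u_*=u_-+u_++u_1$. Substituting $u_*$ into \eqref{eq:crocco} leaves, apart from exponentially small terms, the residual
\[
r=-u_1''-(q_1u_1+q_0\mathcal Iu_*)'.
\]
It is supported in $\supp U''$, where $\mathcal Iu_*=\int_{-1}^1u_-\,dx+\mathcal Iu_1$. Thus $r$ and its derivatives are bounded uniformly in $\beta$.

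The function $u_2=-r/(i\beta w)$ is $\OO(\beta^{-1})$ in $C^2$. Therefore $u_*+u_2$ satisfies the boundary conditions exactly, and the equation up to $\OO(\beta^{-1})$. By \eqref{eq:coer}, $\|u-u_*\|_2\le C\beta^{-1}$. Using \eqref{eq:E} and \eqref{eq:layerint} we conclude that
\begin{align*}
\mathcal Iu(1)&=E(c)-\beta^{-1/2}\sum_\pm\frac1{(c-U_\pm)^2\sqrt{-i(c-U_\pm)}}+\OO(\beta^{-1})\\
&=E'(c_0)\big(c-c_0-\tau\beta^{-1/2}\big)+\OO(\beta^{-1}).
\end{align*}
By Rouch\'e's theorem, $\mathcal Iu(1)$ vanishes at some $c\in B_\beta$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\nu=0$. Let $n_*$ be the number of indices $j$ with $m_j\ge2$.

\medskip
\emph{Step 1:} \emph{The case $n_*\ge2$.}

\smallskip
Arrange the $m_j$ in decreasing order, with repetitions, and let $m$ be the second term. Then $m\ge2$, and by Lemma \ref{lem:ej}(a) the coefficients of Regime I satisfy the assumptions of Lemma \ref{lem:inviscid}. Fix $\delta$ so small that Proposition \ref{prop:chain} applies, and let $\alpha^2=\delta^{2-1/m}$. Then $U$ is unstable at every $R\ge\delta^{-5}/\alpha$.

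\medskip
\emph{Step 2:} \emph{The case $n_*=1$.}

\smallskip
Let $m_l\ge2$. By assumption, one of the endpoints is a simple zero of $U$. Using the symmetries we may suppose that $m_0=1$ and $a_->0$.

In Regime II we have $\kappa_l=\infty$, so $Q_l=0$, and the homogeneous system \eqref{eq:chain} splits into two independent parts. To the left of $x_l$ it reduces to
\[
F_1=\dots=F_l=\kappa_0Q_0,\qquad-Q_0=M'F_1,\qquad M'=\int_{-1}^{x_l}U^2dx.
\]
This part has a nonzero solution exactly when $1+\sigma M'A_{a_-}(z)=0$, and then $F_1\neq0$. By Lemma \ref{lem:TS}, for a fixed large $\sigma$ this equation has an isolated root $z_0\in\C_+$.

If $l<N$, the other part has a nonzero solution exactly when $1+\kappa_N(z)\int_{x_l}^1U^2dx=0$. The left-hand side is holomorphic and tends to $1$ at infinity, so its zeros are isolated. Thus $z_0$ is an isolated resonance.

Given a large $R$, we choose $\delta=(\sigma^{1/2}R)^{-2/7}$, which makes $\beta=\alpha R$. Proposition \ref{prop:chain} shows that $U$ is unstable at $R$.

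\medskip
\emph{Step 3:} \emph{The case $n_*=0$ and $a_-+a_+\ne0$.}

\smallskip
When $n_*=0$, both endpoints are simple zeros. Replacing $U$ by $-U$ if necessary, we may suppose that $a_-+a_+>0$. In Regime II all the $F_j$, $1\le j\le N$, have a common value $F$, and the homogeneous system reduces to
\[
F=\kappa_0Q_0=-\kappa_NQ_N,\qquad Q_N-Q_0=MF,\qquad M=\int_{-1}^1U^2dx.
\]
Where $\kappa_0\kappa_N\ne0$, it has a nonzero solution exactly when
\[
\sigma M+\frac1{A_{a_-}(z)}+\frac1{A_{a_+}(z)}=0,
\]
and then $F\ne0$. Lemma \ref{lem:TS} provides an isolated resonance, and we conclude as in Step 2.

\medskip
\emph{Step 4:} \emph{The case $n_*=0$ and $a_-+a_+=0$.}

\smallskip
Here $U'(-1)=U'(1)$, and the theorem follows from Proposition \ref{prop:equal} and Lemma \ref{lem:cont}(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3d}]
If $\mathbf U$ is not of the stated form, there is a unit vector $\mathbf e$, parallel to the walls and orthogonal to $\mathbf U(1)-\mathbf U(-1)$, such that $\mathbf e\cdot\mathbf U$ is not constant. After a rotation, $\mathbf e$ is the first coordinate vector, and Theorem \ref{thm:main} applies to $U_1$.

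For perturbations independent of $x_3$, the components $(u_1,u_2)$ satisfy the two-dimensional problem for $U_1$. The third component must solve $\LL u_3=-RU_3'u_2$ with $u_3(\pm1)=0$. This problem is solvable because $\Im c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
\emph{Step 1:} \emph{Let $V\in C^\infty([-1,1])$ satisfy $V'>0$ and $V''\le0$, with $V''$ compactly supported in $(-1,1)$. We construct $U$, arbitrarily close to $V$ in $C^2$, which has the same properties and satisfies the assumptions of Proposition \ref{prop:mono}.}

\smallskip
Let $\lambda=\frac12\min V'$, $\Lambda=\max V'$, and $0<\eta\le\lambda/2$. Fix $y\in(-1,0)$, to the left of $\supp V''$, such that
\begin{equation}\label{eq:y}
\Lambda^3(1+y)^2<\lambda^3(1-y)^2.
\end{equation}
For $b\in C_0^\infty((y,1);[0,1])$ define $U$ by
\[
U''=V''-\eta b,\qquad U=V\ \text{ on }[-1,y].
\]
Then $\lambda\le U'\le\Lambda$ and $\|U-V\|_{C^2}\le C\eta$, whatever the choice of $b$.

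For $c\in(U_-,U(y)]$ we have $c-U_-\le\Lambda(1+y)$ and $U_+-c\ge\lambda(1-y)$. By \eqref{eq:y}, this gives $c-U_-<U_+-c$. By \eqref{eq:E}, \eqref{eq:y} and the concavity of $U$, it also gives
\[
E'(c)\ge\frac1{\Lambda^3(1+y)^2}-\frac1{\lambda^3(1-y)^2}>0.
\]
Moreover, $E(c)\to-\infty$ as $c\downarrow U_-$, whereas
\[
E(U(y))\ge-C+\frac\eta{\Lambda^3}\int_y^1\frac{b(x)}{x-y}\,dx,
\]
with $C$ independent of $b$. Since $(x-y)^{-1}$ is not integrable, we can choose $b$ so that $E(U(y))>0$. Then $E$ has a zero $c_0\in(U_-,U(y))$ with all the required properties.

\medskip
\emph{Step 2:} \emph{Conclusion.}

\smallskip
By Proposition \ref{prop:mono} and Lemma \ref{lem:cont}(c), all profiles in a $C^1$ neighborhood of $U$ are unstable for all sufficiently large $R$. Approximate $U''$ uniformly by a strictly negative polynomial and integrate twice. This gives a polynomial in $\mathcal C$ which lies in that neighborhood and is arbitrarily close to $V$ in $C^2$.

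To prove (a), take $V(x)=x$. We restore the boundary values by a change $U\mapsto AU+B$ with $A$ close to $1$, which only rescales $R$.

To prove (b), note that every element of $\mathcal C$ is a $W^{2,p}$ limit of functions $V$ as in Step 1: it suffices to mollify its second derivative and cut it off near $\pm1$. Since $W^{2,p}$ embeds continuously in $C^1$, the union of the above neighborhoods meets $\mathcal C$ in an open and dense subset.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
The second assertion is contained in Lemma \ref{lem:cont}(c). Suppose that the conclusion of the first one fails. Then there are $R_n\to\infty$, $\alpha_n>0$ and $c_n\in\Sigma(\alpha_n,\beta_n)$, with $\beta_n=\alpha_nR_n$ and $\Im c_n\ge0$.

By \eqref{eq:AH2}, $\beta_n\le\beta_0$, and hence $\alpha_n\to0$. By Lemma \ref{lem:cont}(a), $c_n$ is bounded and $\beta_n$ is bounded away from zero. Along a subsequence $(c_n,\beta_n)\to(c,\beta)$, and Lemma \ref{lem:cont}(b) gives $c\in\Sigma(0,\beta)$ with $\Im c\ge0$. This contradicts the assumption.
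\end{proof}

\end{document}
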